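\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\fl}[1]{\lVert #1\rVert_{\mathrm{fl}}}
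\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}

\title{Universality of random matrices with few random parameters\\ and of the SYK model with linear interaction order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ by $N$ Gaussian matrices $H=\sum_{k\le m}g_kA_k$ with deterministic coefficients $A_k$, where the number $m$ of random variables may be as small as $N^\alpha$ for any $\alpha>0$. Under an expansion condition on the coefficients we prove the semicircle law in the bulk down to the scale $N^{-1+\delta}$, and we prove that the eigenvalue gaps at every bulk label agree with those of the GOE or GUE. This gives Wigner--Dyson level statistics for the Sachdev--Ye--Kitaev model of $n$ fermions in its orthogonal and unitary classes, when the interaction order is a multiple of four between $\alpha n$ and $(1-\alpha)n$. It also covers quantum $p$-spin glasses with $p\ge\alpha n$ ($n$, $p$ even) and explicit sums of $N^\alpha$ Pauli strings.
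\end{abstract}

\section{Introduction}

Wigner proposed random matrices as a model for the energy levels of interacting quantum systems. The Hamiltonian of such a system is a very large matrix that depends on comparatively few coupling constants, so its entries are correlated in an extreme way. French and Wong \cite{FW} and Bohigas and Flores \cite{BF} asked whether random matrix statistics survive when only the couplings are random. The best known model of this kind is now the Sachdev--Ye--Kitaev (SYK) model
\begin{equation}\label{eq:syk}
H=\binom nq^{-1/2}\sum_{i_1<\dots<i_q}g_{i_1\dots i_q}\,\psi_{i_1}\cdots\psi_{i_q},\qquad \psi_i\psi_j+\psi_j\psi_i=2\delta_{ij}.
\end{equation}
Numerical work predicts that for $4\mid q$ its level spacings follow the GOE, GUE or GSE according to $n$ modulo $8$ \cite{YLX,GV}.

Bulk universality for matrices with a general correlation structure was proved by Che \cite{Che} and by Ajanki, Erd\H os and Kr\"uger \cite{AEK}, and was extended to polynomially decaying correlations in \cite{EKS}. These results assume that the covariance of the entries is strictly positive definite, so that the matrix has order $N^2$ degrees of freedom. Universality is also known for polynomials of Wigner matrices \cite{GHW}, by means of the loop equations of \cite{BH}, as well as for sparse graphs \cite{HLY}, band matrices \cite{YY} and regular graphs of fixed degree \cite{OAI}. All these models have at least order $N$ random inputs. In \cite{CESq} a single random parameter suffices, but it perturbs a typical sample of a Wigner matrix.

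Much less is known for many-body models. The global density of states was found in \cite{ES} for quantum spin glasses and in \cite{FTW} for the SYK model. Recent work on the SYK model treats the spectral edge \cite{BKM,He1}, a local law and delocalization \cite{BC}, and the eigenvectors \cite{He2}. The global law and the extreme eigenvalues of sparse sums of Pauli strings are studied in \cite{CDBBT,Tropp}, and those of general Gaussian series in \cite{BBvH}. To our knowledge, Wigner--Dyson spacings have not been proved for any of these many-body models when the number of couplings is smaller than the dimension.

In this article we prove the local law and bulk universality when the number $m$ of couplings is an arbitrarily small power of the dimension. The usual three-step strategy (local law, Dyson Brownian motion, comparison) meets two obstacles here. First, the self-energy $\sum_kA_kGA_k$ of the Green's function $G=(H-z)^{-1}$ has only $m$ terms. It need not be bounded once $\im z\ll1/m$, so the stability theory of the matrix Dyson equation does not apply. Second, $H$ lies in a subspace of dimension $m$ and has no GOE or GUE component.

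We build $H$ by a Brownian motion in this subspace, and follow a spectral window that shrinks along a characteristic. We show that the covariance of the remaining noise, restricted to the window, stays close to that of the GOE or GUE. The proof has three main ideas.

1) The levels in the window share a common motion, which can be much larger than their spacing. We remove it by letting the window move with them. We then expand in the difference between the two covariances. In the moving frame the linear part of the resulting hierarchy is triangular and has no growing mode.

2) The hierarchy is infinite, and each step adds one copy of the covariance difference. We close it by showing that finitely many operator norm bounds force every such copy to gain a power of $N$, in every diagram.

3) The SYK model has slowly relaxing observables, namely products of few fermions. We treat them on a mesoscopic scale by dominating each term of the Wick expansion by the corresponding term for a GOE of much smaller dimension.

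Several tools are taken from earlier work. Characteristic flows were used for local laws in \cite{HL,vSW}, and for a hierarchy of resolvent loops in \cite{YY}. The gain of $\sqrt{\im z}$ for each centered observable is the rule found in \cite{CES}. The flattening bounds for matrix chaos are due to Haagerup and Pisier \cite{HP}. Our use of Chebyshev polynomials follows \cite{FS}, and the smoothing of individual eigenvalues is adapted from \cite{LLM}. As in \cite{Che}, the last step uses the theorem of Landon and Yau \cite{LY}.

The article is organized as follows. Section \ref{sec:def} defines the models and states the results. Section \ref{sec:hier} derives the hierarchy and solves it given an a priori bound, which is proved in Section \ref{sec:apriori}. Section \ref{sec:init} provides the initial estimate. The local law is proved in Section \ref{sec:law} and bulk universality in Section \ref{sec:univ}.

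\section{Definition and main results}\label{sec:def}

\subsection{Definition of the model}

Let $A_1,\dots,A_m$ be deterministic Hermitian $N\times N$ matrices, let $g_k$ be independent standard Gaussians, and set
\[
H=\sum_{k=1}^mg_kA_k.
\]
Every centered Gaussian Hermitian matrix has this form with $m\le N^2$, which we assume. Put $\beta=1$ if all $A_k$ are real and $\beta=2$ otherwise. Write $\av Y=N^{-1}\tr Y$. Let $X$ be a GOE matrix if $\beta=1$ and a GUE matrix if $\beta=2$, normalized by $\E XYX=\av Y+(2-\beta)N^{-1}Y^T$.

We will use many auxiliary copies of $H$ and $X$, independent of everything else. The expectation over auxiliary copies is denoted by $\bE$. For a function $F$ of a matrix variable $B$ we write
\[
\D F(B)=\bE F(H)-\bE F(X),
\]
and $\D_a$ denotes the same operation in a variable $B_a$.

An event has \emph{overwhelming probability} if its complement has probability $O(N^{-D})$ for every $D$. We write $Y\prec y$ if, for every $c>0$, $|Y|\le N^cy$ with overwhelming probability. Our results hold under either of the next two conditions.

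\begin{definition}\label{def:exp}
The matrix $H$ is \textbf{expanding} if there is $\e\in(0,1)$ such that
\[
\norm{\D\, B\otimes B}+\norm{\D\, B\otimes B^T}\le N^{-\e},\qquad \norm{\D\, BB_1\cdots B_jB}\prec N^{-\e}
\]
for every fixed $j\ge0$. Here $B_1,\dots,B_j$ are independent, and each is a copy of $H$ or of $X$.
\end{definition}

The first inequality says that $(A_k)$ is a quantum expander in the symmetry class $\beta$. No decay of correlations and no lower bound on the covariance are required.

Next let $N$ be a power of two. A \emph{Pauli string} is a tensor product of $\log_2N$ matrices, each of which is a Pauli matrix or the $2\times2$ identity. The $N^2$ strings are orthonormal for $\av{Y^*Z}$ and satisfy $PQ=\pm QP$ and $P^T=\pm P$. The \emph{Pauli ensemble} of a probability measure $\mu$ on strings is
\[
H=\sum_P\sqrt{\mu(P)}\,g_PP.
\]
Define numbers $s(Q)$ and $s'(Q)$ by
\[
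\sum_P\mu(P)PQP=s(Q)Q,\qquad \sum_P\mu(P)PQP^T=s'(Q)Q.
\]
The \emph{multipliers} of $\mu$ are the $s(Q)$ with $Q\neq I$, together with all the $s'(Q)$ if $\beta=2$.

\begin{definition}\label{def:mix}
A Pauli ensemble is \textbf{mixing} if there are $\e,\e'\in(0,1/2)$ such that $\max_P\mu(P)\le N^{-\e}$, all multipliers have modulus at most $1-\e$, and at most $N^{\e/4}$ multipliers have modulus larger than $N^{-\e'}$.
\end{definition}

\subsection{Main results}

Let $\rho_{sc}$ be the semicircle density on $[-2,2]$, $m_{sc}$ its Stieltjes transform, and $\gamma_i$ its $i/N$ quantile. Eigenvalues $\lambda_i$ are listed in increasing order.

\begin{theorem}[The local law]\label{thm:law}
Let $H$ be expanding or a mixing Pauli ensemble. For any $\kappa,\delta>0$ there is $c>0$ such that, with overwhelming probability,
\[
|\av{(H-z)^{-1}}-m_{sc}(z)|\le N^{-c}\qquad\text{whenever } |\re z|\le2-\kappa,\quad N^{-1+\delta}\le\im z\le20.
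\]
\end{theorem}

\begin{theorem}[Bulk universality]\label{thm:univ}
Let $H$ be expanding or a mixing Pauli ensemble. Fix $\kappa>0$, $l\ge1$ and $O\in C_c^\infty(\R^l)$, and put
\[
\mathcal O_i(Y)=O\Big(\big(N\rho_{sc}(\gamma_i)(\lambda_{i+j}(Y)-\lambda_i(Y))\big)_{1\le j\le l}\Big).
\]
Then $\E\,\mathcal O_i(H)-\E\,\mathcal O_i(X)\to0$ as $N\to\infty$, uniformly in $\kappa N\le i\le(1-\kappa)N$.
\end{theorem}

\begin{corollary}\label{cor:ex}
Fix $\alpha>0$. The conclusions of Theorems \ref{thm:law} and \ref{thm:univ} hold for the following models.
\begin{enumerate}
\item[(a)] The SYK model \eqref{eq:syk} in either parity sector, of dimension $N=2^{n/2-1}$, if $4\mid q$ and $\alpha n\le q\le(1-\alpha)n$. The statistics are GOE for $n\equiv0$ and GUE for $n\equiv2,6\pmod 8$.
\item[(b)] The quantum $p$-spin glass on $n$ qubits, for which $\mu$ is uniform on the strings with $p$ non-identity factors, if $n$ and $p$ are even and $p\ge\alpha n$. The statistics are GOE.
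\item[(c)] The matrix $m^{-1/2}\sum_{k\le m}g_kP_k$ for an explicit list of $m\le N^\alpha$ strings. One may also draw $m\ge N^\alpha$ strings uniformly and then freeze them; the list is suitable with overwhelming probability. The statistics are GUE.
\end{enumerate}
\end{corollary}

\begin{remark}
In (c), $\av{H^2}$ fluctuates on the scale $m^{-1/2}$. Thus the rigidity familiar from Wigner matrices fails, and the exponent $c$ in Theorem \ref{thm:law} must depend on the model.
\end{remark}

\begin{remark}
The proof needs $m$ to be at least a power of $N$. It does not reach the SYK model with fixed $q$. We do not treat the symplectic class $n\equiv4\pmod8$ or non-Gaussian couplings.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
We check Definition \ref{def:mix}. Strings are labelled by vectors $(x,y)$ over $\F_2$. The commutation sign is given by the symplectic form $[\cdot,\cdot]$, and $P^T=(-1)^{x\cdot y}P$. Call $\mathfrak q$ a \emph{refinement} if $\mathfrak q(a+b)=\mathfrak q(a)+\mathfrak q(b)+[a,b]$. Then the $s(Q)$ are the $\mu$-averages of the characters, and the $s'(Q)$ are the averages of $(-1)^{\mathfrak q}$ for the refinements $\mathfrak q$. By Arf's classification, a refinement with $\sum_a(-1)^{\mathfrak q(a)}>0$ equals $x\cdot y$ in a suitable symplectic basis. A change of symplectic basis amounts to a unitary conjugation, up to signs that are absorbed by the $g_P$.

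(a) In a parity sector the even monomials $\psi_I$ are labelled, up to phases, by even subsets of $\{1,\dots,n\}$ modulo complement. The symplectic form is $|I\cap J|$, and a symplectic basis identifies the monomials with Pauli strings. The linear forms are $I\mapsto|I\cap J|$ with $|J|$ even. The refinements are $I\mapsto|I|/2+|I\cap J|$ with $|J|+n/2$ even. If $8\mid n$, the refinement $|I|/2$ vanishes on $q$-sets, and $\sum_{|I|\text{ even}}(-1)^{|I|/2}=\re(1+\ii)^n>0$. So we may assume that $H$ is real. If $n\equiv2\pmod4$, then $|J|$ is odd for every refinement. In both cases each multiplier equals $\E(-1)^{|I\cap J|}$, where $I$ is a uniform $q$-set and $j=\min(|J|,n-|J|)\ge1$.

Match $\min(j,\lfloor\alpha n/4\rfloor)$ elements of $J$ with elements of its complement. Exchanging the first pair that $I$ splits reverses the sign. Each pair is split with conditional probability at least $\alpha^2/2$, given the previous pairs. Hence the multiplier has modulus at most $e^{-cj}$. Also $\max\mu\le2/\binom nq\le N^{-\e}$ for small $\e$. At most $2\sum_{j\le C\e'n}\binom nj$ multipliers exceed $N^{-\e'}$, and this is at most $N^{\e/4}$ for small $\e'$.

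(b) The parity of the number of non-identity factors is a refinement with $\sum(-1)^{\mathfrak q}=(-2)^n>0$, so we may assume that $H$ is real. Let $Q$ have support $J$ and let $I$ be a uniform $p$-set. By Hoeffding's comparison with sampling with replacement, $|s(Q)|\le\E3^{-|I\cap J|}\le(1-2\alpha/3)^{|J|}$. We conclude as in (a).

(c) It suffices to bound all multipliers by $N^{-c}$, since $\sum\mu(P)^2=N^{-2}\sum s(Q)^2$ then bounds the atoms. For a random list this follows from Hoeffding's inequality. For an explicit list we use small-bias sets, as in \cite{AS}. Let $N=2^n$ and $b=N^{-\alpha/5}$. By \cite{AGHP} there is an explicit multiset $A\subset\F_2^n$ of size $O(n^2/b^2)$ on which every nontrivial character has average of modulus at most $b$. Its atoms are at most $b+1/N$. Take $(x,y)\in A\times A$. Then $|s(Q)|\le b$ for $Q\ne I$, and averaging first over $x$ gives $|s'(Q)|\le2b+1/N$.
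\end{proof}

\section{Derivation of the hierarchy}\label{sec:hier}

\subsection{The moving frame}

Fix a small $\phi_0>0$ and let $\phi\in[\phi_0,\pi-\phi_0]$. All estimates are uniform in $\phi$, in time and in the spectral parameters
\[
\zeta\in\cZ=\{re^{\pm\ii\phi}:1\le r\le30/\sin\phi_0\}.
\]
For a Hermitian matrix $K$, real if $\beta=1$, and a time $0\le t\le1-1/N$, define
\begin{gather*}
\eta=1-t,\qquad L=N\eta,\qquad\tau(Y)=L^{-1}\tr Y,\qquad\norm Y_2=\tau(Y^*Y)^{1/2},\\
w(\zeta)=\zeta+t/\zeta,\qquad R(\zeta)=(K-w(\zeta))^{-1},\qquad f(\zeta)=\av{R(\zeta)}+1/\zeta,\\
z=w(e^{\ii\phi}),\qquad E=\re z,\qquad G=R(e^{\ii\phi}),\qquad\rho=\av{\im G},\qquad\om=\eta|G|.
\end{gather*}
The Stieltjes transform of the semicircle law of variance $t$ equals $-1/\zeta$ at $w(\zeta)$, so $f$ is the error in the local law. The weight $\om$ describes a window of width $\eta$ around $E$, which should contain about $L$ eigenvalues. We write $\partial$ for the derivative in $\zeta$. On $\cZ$ we have
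\[
|\partial w|\asymp1,\qquad|\im w|\asymp\eta+|\zeta|-1,\qquad|w-E|\le C|\im w|.
\]
Hence $\eta|R(\zeta)|\le C\om$ and $\norm\om\le C$. Conversely, summing over the $O(\log N)$ numbers $r_j=1+(2^j-1)\eta\le3$ gives
\begin{equation}\label{eq:omplus}
\om\le C(1+\norm K)\,\om_+,\qquad\om_+:=\sum_j\eta\im R(r_je^{\ii\phi}).
\end{equation}

The mean velocity of the levels in the window under a perturbation $B$, and the centered and rescaled perturbation, are
\[
v(B)=\rho^{-1}\av{B\im G},\qquad\ell(B)=\eta^{-1/2}(B-v(B)).
\]
By construction,
\begin{equation}\label{eq:center}
\tau(\ell(B)\im G)=0.
\end{equation}
In expressions such as $v(H)$ and $\ell(X)$, the argument is an auxiliary copy.

Let $H_t=\sum_kb_k(t)A_k$, where the $b_k$ are independent Brownian motions. Starting from a time $t_*$ chosen in Section \ref{sec:init}, define
\begin{equation}\label{eq:flow}
K_t=H_t-\xi_t,\qquad\dd\xi_t=\sum_kv_t(A_k)\,\dd b_k(t),\qquad\xi_{t_*}=0.
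\end{equation}
A subscript $t$ means evaluation at $(K_t,t)$. The coefficients are smooth and $|v(A_k)|\le\norm{A_k}$, so there is a unique strong solution.

Under either of our hypotheses $\norm{\E H^2}\le3$, and thus $\norm{H_t}\prec1$. Also $\rho^{-1}\le C(1+\norm K)^2/\eta$. Consequently the random variables below have $L^p$ norms at most $C_pN^C$, and the same is true of their Lipschitz constants in $\zeta$. We will use without comment that bounds with $\prec$ then pass to conditional expectations and time integrals, and hold simultaneously in $\zeta$.

\subsection{Diagrams}

\begin{definition}
An \textbf{arc} of order $n\ge0$ is a matrix $\eta^{n+1}\partial^nR(\zeta)$ with $\zeta\in\cZ$. A \textbf{leg} is a matrix $\ell(B_a)$. A \textbf{loop} is a trace
\[
\tau\big(F_1\ell(B_{a_1})F_2\ell(B_{a_2})\cdots F_p\ell(B_{a_p})\big),\qquad p\ge1,
\]
where the $F_i$ are arcs, and where $F_1$ has positive order if $p=1$. A \textbf{bubble} of order $n\ge0$ is a number $\eta^n\partial^n(f\,\partial w)(\zeta)$. A \textbf{diagram} is a function of $(K,t)$ of the form
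\[
\Gamma=\rho^{-i}\;\D_1\cdots\D_k\big[\text{product of loops}\big]\cdot\big[\text{product of $e$ bubbles}\big],\qquad i\ge0,
\]
in which each of the variables $B_1,\dots,B_k$ occurs exactly twice and no other variable occurs. We call these variables the \textbf{chords} of $\Gamma$.
\end{definition}

The \emph{type} of a diagram consists of all its data except the spectral parameters; it never depends on $N$. Products and complex conjugates of diagrams are diagrams. A \emph{mixture} is an integral, over finitely many types and over their spectral parameters, against a deterministic complex measure of bounded total variation. The measure may depend on $t$.

\begin{lemma}\label{lem:arcs}
(a) A product of two or more arcs is a mixture of $\eta\im G$ and of arcs of positive order.

(b) For any $c,D>0$, an arc equals $\sum_ic_i\eta R(\zeta_i)+O(N^{-D})$, with deterministic $c_i$ and $\zeta_i\in\cZ$ such that $\sum|c_i|\le CN^c$. Likewise $|\eta^n\partial^nf|\le CN^c\sup_\cZ|f|+CN^{-D}$.
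\end{lemma}

\begin{proof}
(a) By induction it suffices to treat two arcs. We differentiate the identity
\[
R(\zeta)R(\zeta')=\frac{R(\zeta)-R(\zeta')}{(\zeta-\zeta')(1-t/(\zeta\zeta'))}.
\]
If $\zeta$ and $\zeta'$ lie on the same ray, then $|1-t/(\zeta\zeta')|\asymp1$ and the divided difference is an average of $\partial R$. This proves the claim in that case.

Otherwise put $\Delta=\eta+|\zeta|+|\zeta'|-2\ge\eta$. The derivatives of order $j$ of the reciprocal of the denominator are $O(\Delta^{-1-j})$. So the terms in which $R$ is differentiated have the required form. The remaining term is $O(\eta^2/\Delta)(R(\zeta)-R(\zeta'))$. Here $R(\zeta)-R(\zeta')$ equals $\pm2\ii\im G$ plus integrals of $\partial R$ over segments of total length at most $\Delta$.

(b) Use a finite difference formula with $M$ points at spacing $N^{-c/(n+1)}\eta$ along the ray, where $M$ is large. The remainder is controlled by $\norm{\eta^{M+1}\partial^MR}\le C_M$.
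\end{proof}

By part (a) we may allow a product of arcs wherever an arc occurs in a loop. This includes loops with one leg, because there the term $\eta\im G$ vanishes by \eqref{eq:center}. This cancellation is the purpose of the moving frame. We may also allow traces of products of arcs without legs, since the trace $\tau$ of an arc is a bounded constant plus a mixture of bubbles. The result is always a mixture of diagrams with the same chords and at least as many bubbles.

With $x=\eta^{-1/2}X$ we have $\ell(X)=x-\rho^{-1}\tau(x\,\eta\im G)$ and
\begin{equation}\label{eq:wick}
\begin{split}
\bE\,\tau(xYxZ)&=\tau(Y)\tau(Z)+(2-\beta)L^{-1}\tau(Y^TZ),\\
\bE\,\tau(xY)\tau(xZ)&=L^{-2}\big(\tau(YZ)+(2-\beta)\tau(Y^TZ)\big).
\end{split}
\end{equation}
If $\beta=1$, arcs and legs are symmetric, so a transpose only reverses a product.

\subsection{Evolution of diagrams}

Let $\eta^{a(\Gamma)}$ be the total explicit power of $\eta$ in $\Gamma$, coming from $\tau$, the arcs, the legs and the bubbles. A bubble contributes its order to $a(\Gamma)$. A loop with $p$ legs and arcs of orders $n_i$ contributes $p/2-1+\sum n_i$. By our restriction on loops with one leg,
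\begin{equation}\label{eq:apos}
a(\Gamma)\ge0.
\end{equation}
Let $\cL$ be the generator of $(K_t,t)$.

\begin{lemma}\label{lem:gen}
Let $\Gamma$ have $k$ chords and $e$ bubbles, and let $a=a(\Gamma)$. Then $\eta^{1+a}\cL(\eta^{-a}\Gamma)$ is a mixture of terms of four kinds:
\begin{enumerate}
\item[(i)] a diagram with $k$ chords, $e$ bubbles and one more loop than $\Gamma$;
\item[(ii)] a diagram with $k$ chords and at least $e+1$ bubbles;
\item[(iii)] $L^{-1}$ times a diagram with $k$ chords and at least $e-2$ bubbles;
\item[(iv)] a diagram with $k+1$ chords and at least $e-2$ bubbles.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nabla_b$ be the derivative in $K$ in the fixed direction $\eta b$. Then $\eta\cL=\eta\partial_t+\frac12\bE\nabla^2_{\ell(H)}$, which we write as
\[
\eta\cL=\tfrac12\D\nabla^2_{\ell(B)}+\tfrac12\bE\big(\nabla^2_{\ell(X)}-\nabla_x^2\big)+\cL_0,\qquad\cL_0=\eta\partial_t+\tfrac12\bE\nabla_x^2.
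\]
Because of the factor $\eta^{-a}$, the time derivative does not act on the explicit powers of $\eta$.

Since $\nabla_b(\eta R)=-(\eta R)b(\eta R)$, the derivative of an arc is a combination of terms $FbF'$ with arcs $F,F'$. The density $\rho$ and the legs depend on $Y=\eta\im G$. A variation $\dot Y$ changes them by
\begin{equation}\label{eq:var}
\dot\rho=\tau(\dot Y),\qquad\dot\ell(B)=-\rho^{-1}\tau(\dot Y\ell(B))\,I.
\end{equation}
Thus differentiating a leg moves it into a new trace. Each derivative destroys at most one bubble, and every new trace with exactly one leg contains a product of arcs. Hence the first operator gives terms of kind (iv). In each term of the second operator, at least one $x$ lies in a separate factor $\tau(x\,\eta\im G)$. By \eqref{eq:wick} these terms are of kind (iii).

For $\cL_0$ we use the chain rule and the identities
\begin{equation}\label{eq:L0}
\eta^{-1}\cL_0R=fR^2+\frac{2-\beta}NR^3,\qquad\eta^{-1}\cL_0(f\,\partial w)=f\,\partial f+\frac{2-\beta}N\av{R^3}\,\partial w.
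\end{equation}
They follow from $\partial_tw=1/\zeta$ and $\partial f=\av{R^2}\partial w-\zeta^{-2}$, and may be differentiated in $\zeta$. Together with \eqref{eq:var}, they show that the first order terms of the chain rule are of kinds (ii) and (iii).

In a second order term, two arcs or bubbles are each differentiated once. If the two copies of $x$ lie in different traces, the term is of kind (iii). By \eqref{eq:var}, they lie in the same trace only when they come from two different arcs of one loop. Then \eqref{eq:wick} gives a term of kind (iii), and a term in which the loop is cut in two. Each part contains a leg and a product of arcs, so this term is of kind (i).
\end{proof}

The next proposition says that any power gain per chord improves to the gain present at the initial time. It is the reason why exponents do not deteriorate from scale to scale.

\begin{proposition}\label{prop:improve}
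Let $t_*\le T\le1-N^{-1+\delta}$ and $0<3\nu\le\min(\theta,\delta)$. Suppose that there is $c>0$ such that every diagram satisfies
\[
\Gamma_{t_*}\prec N^{-\theta k-\nu e},\qquad\Gamma_t\prec N^{-c(k+e)}\quad(t_*\le t\le T).
\]
Then every diagram satisfies $\Gamma_t\prec N^{-\theta k-\nu e}$ for $t_*\le t\le T$.
\end{proposition}

\begin{proof}
For a type $\Gamma$, let $y(\Gamma)$ be the supremum of $|\E\Gamma_t|$ over $t\le T$ and the spectral parameters. Apply It\^o's formula to $\eta^{-a}\Gamma$. By \eqref{eq:apos}, $(\eta_t/\eta_s)^a\le1$ for $s\le t$. Since $\int\dd s/\eta_s\le\log N$, Lemma \ref{lem:gen} gives
\[
y(\Gamma)\prec N^{-\theta k-\nu e}+\sum_{\text{(i),(ii),(iv)}}y(\Gamma')+N^{-\delta}\sum_{\text{(iii)}}y(\Gamma').
\]
Iterate this inequality, stopping each branch after $M$ steps of kinds (ii)--(iv). A diagram with $k$ chords has at most $2k$ loops, so there cannot be more than $2k$ consecutive steps of kind (i). The iteration is therefore finite.

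Let $j$ count the steps of kind (iii) along a branch. The quantity $\delta j+\theta k+\nu e$ never decreases. Hence all contributions of initial values are bounded by $N^{-\theta k-\nu e}$, with the original $k$ and $e$. The quantity $3j+3k+e$ increases at every step of kinds (ii)--(iv). By the second hypothesis the stopped branches thus contribute $O_\prec(N^{-\min(c,\delta)M/3})$. Taking $M$ large gives $y(\Gamma)\prec N^{-\theta k-\nu e}$. Apply this to the diagrams $|\Gamma|^{2p}$ and use Markov's inequality.
\end{proof}

\section{The a priori bound}\label{sec:apriori}

The main result of this section is Proposition \ref{prop:short}. It supplies the second hypothesis of Proposition \ref{prop:improve} while $\eta$ decreases by a small power of $N$.

\subsection{Regular matrices}

We absorb the weight $\om$ into the legs. Put
\begin{gather*}
B^\circ=\eta^{-1/2}\om^{1/2}B\om^{1/2},\qquad\tilde B=\om^{1/2}\ell(B)\om^{1/2}=B^\circ-\eta^{-1/2}v(B)\om,\\
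u(\zeta)=\eta\,\om^{-1/2}R(\zeta)\om^{-1/2},\qquad\cS[Y]=\D\,\tilde BY\tilde B.
\end{gather*}
Note that $\norm{u(\zeta)}\le C$ and $\tau(Z\cS[Y])=\tau(\cS[Z]Y)$. A \emph{letter} $h$ is a matrix $\tilde H$ or $\tilde X$ built from an auxiliary copy. Distinct letters use independent copies.

\begin{definition}\label{def:reg}
Let $\Phi\le\Psi$ be fixed negative powers of $N$ with $L^{-1}\le\Psi$. A random matrix $K$ is \textbf{$(\Phi,\Psi)$-regular} at time $t$ if
\begin{enumerate}
\item[(R0)] $\norm K\prec1$ and $f(\zeta)\prec\Psi$;
\item[(R1)] $\norm{\D\,\tilde B\otimes\tilde B}+\norm{\D\,\tilde B\otimes\tilde B^T}\prec\Phi$;
\item[(R2)] $\sup\{|\D\,\tau(Y\tilde B)\tau(Z\tilde B)|:\norm Y_2,\norm Z_2\le1\}\prec\Phi$;
\item[(R3)] $\tau(u(\zeta)\cS[u(\zeta')])\prec\Phi$;
\item[(R4)] $\norm{\cS[u(\zeta_0)h_1u(\zeta_1)\cdots h_ju(\zeta_j)]}\prec\Phi$ for each fixed $j\ge0$ and distinct letters $h_i$.
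\end{enumerate}
\end{definition}

By (R0), $\rho\asymp1$ with overwhelming probability. The second norm in (R1) is the norm of $\cS$ with respect to $\norm\cdot_2$.

\begin{lemma}\label{lem:toreg}
Let $\Phi,\Psi$ be as above. If $\norm K\prec1$ and every diagram satisfies $\Gamma\prec\Phi^k\Psi^e$, then $K$ is $(\Phi,\Psi)$-regular.
\end{lemma}

\begin{proof}
Conditions (R0) and (R3) are bounds on single diagrams. In the other conditions, \eqref{eq:omplus} allows us to replace the outer factors $\om^{1/2}$ by $\om_+^{1/2}$. The trace of the $2p$-th power of either operator in (R1) is then $L^2$ times a combination of $(\log N)^{C}$ diagrams with two loops and $2p$ chords. Since $p$ is arbitrary, (R1) follows. The squared Hilbert--Schmidt norm of the form in (R2) is $\D_1\D_2\,\tau(\tilde B_1\tilde B_2)^2\prec\Phi^2$.

Let $Y$ be the matrix in (R4). Expand $\bE\,\tau((YY^*)^p)$ by Wick's formula in the letters $h_i$. Write each contraction of two copies of $H$ as $\D$ plus a contraction of two copies of $X$, and evaluate all contractions of $X$ by \eqref{eq:wick}. This gives $(\log N)^{C}$ mixtures of diagrams with at least $2p$ chords. Hence $\bE\norm Y^{2p}\prec L\Phi^{2p}$ for every $p$.
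\end{proof}

Until the end of Subsection \ref{sub:gain}, $K$ is $(\Phi,\Psi)$-regular.

\begin{lemma}\label{lem:basic}
Let $h$ be a letter.
\begin{enumerate}
\item[(a)] $\tau(\om)+\norm h+\norm h_2\prec1$, and $\bE h^2\le\Upsilon(\om+\Phi)$ for a scalar $\Upsilon\prec1$.
\item[(b)] $\tau(Yh)\prec\Psi^{1/2}\norm Y_2$ if $Y$ does not depend on the copy defining $h$.
\item[(c)] $\bE\,hYh=\tau(\om Y)\om+\mathcal E[Y]$, where the map $\mathcal E$ has norm $\prec\Psi$ for $\norm\cdot_2$ and norm $\prec1$ for $\norm\cdot$.
\item[(d)] If $\norm{u-u(\zeta)}_2\le\Lambda$ and $\norm{u'-u(\zeta')}_2\le\Lambda$ with $\Lambda\ge1$, then $\norm{\cS[u]}_2\prec\Lambda\Phi^{1/2}$ and $\tau(u'\cS[u])\prec\Lambda^2\Phi^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:omplus} and (R0), $\tau(\om)\prec1$, and so $\norm\om_2\prec1$. By \eqref{eq:wick},
\begin{equation}\label{eq:Xcirc}
\bE X^\circ YX^\circ=\tau(\om Y)\om+(2-\beta)L^{-1}\om Y^T\om,\qquad\eta^{-1/2}v(X)\prec L^{-1}.
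\end{equation}
A Gaussian series satisfies $\norm h\prec\norm{\bE h^2}^{1/2}$ and $\norm h_2\prec\tau(\bE h^2)^{1/2}$. This proves (a)--(c) for $\tilde X$. For $\tilde H$, (b) and (c) then follow from (R2) and (R1). By \eqref{eq:omplus} there is a combination $u_+\ge I$ of the $u(\zeta)$ whose coefficients have total size $\prec1$. Hence
\[
\bE\tilde H^2\le\bE\tilde Xu_+\tilde X+\cS[u_+],\qquad\tau(\bE\tilde H^2)\le\bE\,\tau(u_+\tilde Xu_+\tilde X)+\tau(u_+\cS[u_+]),
\]
and (a) follows from (R4) and (R3).

By (a), $\tau(|\cS[u(\zeta)]|)\prec1$. Together with (R4) this gives $\norm{\cS[u(\zeta)]}_2^2\prec\Phi$. Now (d) follows from (R1) and (R3).
\end{proof}

The next lemma compares a perturbed resolvent with the weight of $K$.

\begin{lemma}\label{lem:res}
Let $\Lambda$ be a fixed positive power of $N$, and let $V=\eta(c_1\ell(H)+c_2\ell(X))$ with $c_1,c_2\in[0,1]$. With overwhelming probability,
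\begin{equation}\label{eq:form}
\pm V\le\tfrac14|K-E-\ii\Lambda\eta|.
\end{equation}
Simultaneously for all $w\notin\R$ and $\zeta\in\cZ$, the matrix $u=\eta\,\om^{-1/2}(K+V-w)^{-1}\om^{-1/2}$ satisfies
\[
\norm u\prec\frac{\max(\Lambda\eta,|w-E|)}{|\im w|},\qquad\norm{u-u(\zeta)}_2\prec\Big(1+\frac{|w-w(\zeta)|}\eta\Big)\norm u.
\]
\end{lemma}

\begin{proof}
Let $J_y=|K-E-\ii y|^{1/2}$ and $Z=|K-z|^{1/2}J_{\Lambda\eta}^{-1}$. Then $\norm Z\le1$, $Z\om Z\le\Lambda^{-1}$, and $J_{\Lambda\eta}^{-1}VJ_{\Lambda\eta}^{-1}=Z(c_1\tilde H+c_2\tilde X)Z$. By Lemma \ref{lem:basic}(a) this Gaussian series has variance $\prec\Lambda^{-1}+\Phi$. This proves \eqref{eq:form}.

Put $y=\max(\Lambda\eta,|w-E|)$, $w'=E+\ii y$ and $G'=(K+V-w')^{-1}$. By \eqref{eq:form}, $J_y^{-1}(K+V-w')J_y^{-1}$ is within $1/4$ of a unitary matrix, so $\norm{J_yG'J_y}\le2$. We have
\[
(K+V-w)^{-1}=G'+(w-w')G'\big(1+(w-w')(K+V-w)^{-1}\big)G'.
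\]
Since $\norm{J_y^{-1}}^2\le1/y$ and $|K-z|\le J_y^2$, this gives the bound on $\norm u$. The second bound follows from
\[
u-u(\zeta)=-u(\zeta)\big(c_1\tilde H+c_2\tilde X-\eta^{-1}(w-w(\zeta))\om\big)u.\qedhere
\]
\end{proof}

\subsection{Concentration inequalities}

Let $Y=\sum Y_{k_1\dots k_j}\,g^1_{k_1}\cdots g^j_{k_j}$ be a matrix or a scalar that is multilinear in independent Gaussian vectors. For $I\subset\{1,\dots,j\}$, the \emph{flattening} $Y_I$ is the block matrix of the coefficients, with rows indexed by $(k_i)_{i\in I}$ and columns by the other indices. Let $\fl Y=\max_I\norm{Y_I}$. For fixed $j$ and polynomially bounded dimensions,
\begin{equation}\label{eq:flat}
\fl Y^2\le\bE\norm Y^2,\qquad\norm Y\prec\fl Y.
\end{equation}
For $j=1$ these are Jensen's inequality and the noncommutative Khintchine inequality. The general case follows by iteration \cite{HP}.

\begin{lemma}\label{lem:long}
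Let $W=Y_0h_1Y_1\cdots h_jY_j$, where the letters are distinct, and the $Y_i$ are contractions that do not depend on them.
\begin{enumerate}
\item[(a)] If $\Psi^r\le N^{-10}$ and $j\ge2r$, then $\norm{\cS[W]}\prec\Psi^{1/4}$.
\item[(b)] Let $F$ be an entry of $W$. If $I$ separates $b$ disjoint pairs $\{i,i+1\}$, then $\norm{F_I}\prec\Psi^{b/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It suffices to bound the flattenings of $Y=\bE_h\,hWh$ for a further letter $h$. Taking adjoints if necessary, assume $|I^c|\ge r$. Let $W'$ be $W$ with the letters in $I$ replaced by new copies, and let $h'$ be a new copy of $h$. Then $Y_IY_I^*$ is a flattening of
\[
\bE_{h,h'}\ h\;\bE_{I^c}\big[W\,hh'\,W'^*\big]\,h'.
\]
By \eqref{eq:flat} it is enough to bound this matrix by $\Psi^{1/2}$. The expectations over $I^c$ are nested around $hh'$. Expand each of them by Lemma \ref{lem:basic}(c). The term containing only the maps $\mathcal E$ has norm $\prec N\Psi^r$. In any other term, the innermost trace has the form $\tau(Zhh')$, where $\norm Z_2\prec1$ and $Z$ does not depend on $h,h'$. This trace is $\prec\Psi^{1/2}$ by Lemma \ref{lem:basic}(b), and all later operations are bounded in operator norm.

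(b) We have $\norm{F_I}^4\le\tr(F_IF_I^*)^2$. This trace is an entry of the expectation of a tensor product $W\otimes\bar W\otimes W\otimes\bar W$ of four copies of the word. The letters in $I$ are shared by the factors $1,4$ and by the factors $3,2$. The other letters are shared by $1,2$ and by $3,4$. With $T=\bE\,h\otimes\bar h$, the expectation is a product of operators $T_{14}T_{32}$ and $T_{12}T_{34}$, separated by the contractions $\mathbf Y_i=Y_i\otimes\bar Y_i\otimes Y_i\otimes\bar Y_i$.

By Lemma \ref{lem:basic}(c), $T=\Omega\Omega^*+O_\prec(\Psi)$, where $\Omega=L^{-1/2}\sum\om_{xy}e_x\otimes e_y$ has norm $\prec1$. Contracting $\Omega_{14}^*$, $\mathbf Y_i$ and $\Omega_{12}$ leaves $L^{-1}$ times a product of two copies of $\om$ and contractions, up to transposition. Hence $\norm{T_{14}\mathbf Y_iT_{12}}\prec\Psi$, and the same holds in the opposite order. Each separated pair gives one such factor.
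\end{proof}

\subsection{A gain for each chord}\label{sub:gain}

In this subsection $\Lambda\ge1$, and $\Xi\ge\Psi^{1/4}$ is a fixed negative power of $N$. Let $(u_\zeta)_{\zeta\in\cZ}$ be random matrices that do not depend on the letters. We write $u_i$ for arbitrary members of this family. Assume that, for every $j\ge0$ and distinct letters $h_i$,
\begin{equation}\label{eq:hyp}
\norm{u_\zeta}+\norm{u_\zeta-u(\zeta)}_2\prec\Lambda,\qquad\norm{\cS[u_0h_1u_1\cdots h_ju_j]}\prec\Lambda^{j+1}\Xi.
\end{equation}
We consider traces
\begin{equation}\label{eq:trace}
\tau(Yh_1u_1h_2\cdots u_{n-1}h_n),\qquad n\ge1.
\end{equation}
Here $Y$ does not depend on the letters. Either $\norm Y+\norm Y_2\prec\Lambda$, or $n\ge2$ and $Y$ is one of the $u_\zeta$. In a product of such traces a letter may occur once or twice. A letter that occurs once is called \emph{open}. A letter that occurs twice is a chord, and $\D$ is applied to it.

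\begin{lemma}\label{lem:gain}
Assume \eqref{eq:hyp}.
\begin{enumerate}
\item[(a)] A single trace \eqref{eq:trace}, with $\D$ applied to the letters that occur twice in it, is $\prec\Lambda^n\Psi^{1/2}$.
\item[(b)] A product of traces \eqref{eq:trace} with $k$ chords and $n$ occurrences of letters in total is $\prec\Lambda^nN^{-ck}$. The constant $c>0$ depends only on the exponent of $\Xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each matrix $u_i$ or $Y$ costs one factor $\Lambda$, and we omit these factors. To \emph{freeze} a chord means to bound the two expectations in its $\D$ separately, by conditioning on the letter.

(a) If some letter occurs only once, use Lemma \ref{lem:basic}(b). The rest of the product has $\norm\cdot_2\prec1$, because it contains another letter or equals $Y$ with $n=1$. Otherwise freeze all chords but one. We get $\tau(Z\cS[Z'])$, where each of $Z,Z'$ is a single $u_\zeta$ or has $\norm\cdot_2\prec1$. Now use (R1) and Lemma \ref{lem:basic}(d).

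(b) Fix $r$ with $\Xi^r\le N^{-10}$, and put $n_0=16r^3$. Let $p$ be the number of traces. By (a) the product is $\prec\Psi^{p/2}$, so we may assume $p\le k/(100n_0^2)$.

In each trace, starting after $Y$, mark off as many consecutive \emph{segments} as possible with exactly $n_0$ chord ends each. The rest of the trace, including $Y$, is its remainder. Segments and remainders are called \emph{pieces}. The number $s$ of segments satisfies $s\ge2k/n_0-p\ge k/n_0$, and therefore $p\le s/(100n_0)$. Each segment has at least one of the following properties:
\begin{enumerate}
\item it contains both ends of a chord;
\item it is joined to one other piece by at least $r^2$ chords;
\item it is joined to at least $16r$ other pieces, and contains no whole chord.
\end{enumerate}
One of these properties is shared by at least $s/3$ segments.

\emph{Case 1.} In each of these segments choose an innermost chord, and freeze all other chords. The letters inside a chosen chord are distinct, so \eqref{eq:hyp} applies. Since $|\tau(Z)|\le N\norm Z$, the product is $\prec N^p\,\Xi^{s/3}$.

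\emph{Case 2.} Connect two pieces if they share at least $r^2$ chords. This graph has at least $s/6$ edges and degrees at most $n_0$, so it has a matching of size at least $s/(12n_0)$. Let $W,W'$ be matched pieces. By the Erd\H os--Szekeres theorem, $r$ of their common chords occur in the same order in both, or in opposite orders. Choose such $r$ chords for each matched pair and freeze the others. Applying the chosen $\D$'s to $W\otimes W'$, or to $W\otimes W'^T$, gives a product of bounded operators and of $r$ operators from (R1). So each of the $N^4$ entries of this tensor is $\prec\Phi^r\le N^{-10}$. Expanding the matched pairs in matrix units bounds the product by $N^{p-s/(12n_0)}$.

\emph{Case 3.} Condition on the open letters and freeze the chords that lie within one piece. For each other chord, fix one of the two terms of $\D$. Fix also the matrix indices between consecutive pieces, at a cost $N^{s+p}$. Each piece is now a scalar that is multilinear in its external letters. The expectation is the contraction of their coefficient tensors along the chords.

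Given any ordering of the pieces, we can perform this contraction one piece at a time. Each piece then acts as a linear map from its indices shared with earlier pieces to those shared with later pieces. The contraction is thus bounded by the product of the norms of these flattenings. All of them are $\prec1$ by \eqref{eq:flat}.

In each segment with the third property choose $16r$ chords leading to distinct pieces, and group them into $8r$ consecutive pairs. In a uniformly random ordering, a given pair leads to one earlier and one later piece with probability $1/3$. Hence some ordering separates at least $8rs/9$ pairs in total. Between the two members of a separated pair there are two consecutive external letters that are separated. By Lemma \ref{lem:long}(b), the product is $\prec N^{s+p}\,\Xi^{8rs/9}\le N^{p-s}$.

In every case we obtain the bound $N^{-s/(20n_0)}\le N^{-k/(20n_0^2)}$.
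\end{proof}

\subsection{Propagation over a short time}

We use the following matrix martingale inequality; see \cite{BGM}. If $M$ is a $d_1\times d_2$ matrix of Brownian stochastic integrals with $M_0=0$, then for $x,y>0$,
\begin{equation}\label{eq:mart}
\mathbb P\Big(\sup_t\norm{M_t}\ge xy,\ \Big\|\int\dd M\,\dd M^*\Big\|\vee\Big\|\int\dd M^*\dd M\Big\|\le y^2\Big)\le(d_1+d_2)e^{-x^2/2}.
\end{equation}

\begin{proposition}\label{prop:short}
Let $K_{t_0}$ be $(\Psi,\Psi)$-regular with $\Psi=N^{-\nu}$. There are $\kappa,c>0$, depending only on $\nu$, with the following property. For $t\ge t_0$ with $\eta_t\ge\max(N^{-\kappa}\eta_{t_0},N^{-1})$, every diagram satisfies $\Gamma_t\prec N^{-c(k+e)}$, and $v_t(H)-v_{t_0}(H)\prec N^{-c}$.
\end{proposition}

\begin{proof}
In this proof $\eta,\tau,\om,v,\ell,\cS$, $u(\zeta)$ and the letters refer to time $t_0$. Put $\Lambda=N^\kappa$ and $\Xi=\Psi^{1/8}$, and fix $r$ with $\Xi^r\le N^{-10}$. The exponents $C$ of $\Lambda$ depend only on $\nu$, and $\kappa$ is chosen last. Let
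\[
u_\zeta=u_\zeta(t)=\eta\,\om^{-1/2}R_t(\zeta)\om^{-1/2}.
\]
A \emph{word} is a product $W=u_0h_1u_1\cdots h_ju_j$, $j\ge0$, whose letters are open or are chords, with $\D$ applied to the chords. Put $y_t(W)=\fl{\cS[W]}$, where the flattenings are taken in the open letters.

\emph{Step 1: stopping.} Write $K_t=K_{t_0}+V_t-\xi'_t$, where
\[
V_t=\sum_k(A_k-v(A_k))(b_k(t)-b_k(t_0)),\qquad\xi_t'=\sum_k\int_{t_0}^t(v_s-v)(A_k)\,\dd b_k(s).
\]
Let $\mathsf T$ be the first time at which $|\xi'_t|\ge\eta$, or $\sup_\cZ|f_t|\ge\Psi^{1/4}$, or $y_t(W)\ge\Xi$ for some word with no chords and fewer than $2r$ letters. By regularity, $\mathsf T>t_0$ with overwhelming probability. In Steps 1--4 all bounds at time $t$ are on the event $\{t_0<\mathsf T,\ t\le\mathsf T\}$.

Given $K_{t_0}$, the matrix $V_t$ has the law of $c_1\eta\ell(H)$ with $c_1\le1$. Lemma \ref{lem:res} with $w=w_t(\zeta)+\xi_t'$ gives
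\[
\norm{u_\zeta}+\norm{u_\zeta-u(\zeta)}_2\prec\Lambda^2.
\]
Thus \eqref{eq:hyp} holds with $\Lambda^4$ in place of $\Lambda$. Its second part follows from the stopping rule and \eqref{eq:flat} if $j<2r$, and from Lemma \ref{lem:long}(a) otherwise. So Lemma \ref{lem:gain} is available.

Next, $\im u(e^{\ii\phi})=\om\sin\phi$, and so $\norm{\im u_{e^{\ii\phi}}}_2\prec\Lambda^2$. Since $\rho_t\asymp1$, Lemma \ref{lem:basic}(b) gives
\begin{equation}\label{eq:chi}
\chi(B):=\eta^{-1/2}(v_t-v)(B)=\rho_t^{-1}\tau(\tilde B\im u_{e^{\ii\phi}})\prec\Lambda^2\Psi^{1/2}
\end{equation}
for $B=H,X$. In particular $\sup_{t\le\mathsf T}|\xi_t'|\prec\eta\Lambda^2\Psi^{1/2}$.

\emph{Step 2: the generator.} Use the time variable $(t-t_0)/\eta\in[0,1]$. Let $\tilde\nabla_h$ be the derivation with $\tilde\nabla_hu_\zeta=-u_\zeta hu_\zeta$. The noise in \eqref{eq:flow} acts by $\tilde\nabla$ in the direction $\tilde H-\chi(H)\om$. Hence the generator equals
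\begin{equation}\label{eq:gen2}
\tfrac12\D\tilde\nabla^2_{\tilde B}+\big(\eta\partial_t+\tfrac12\bE\tilde\nabla^2_{X^\circ}\big),
\end{equation}
up to terms with a factor $\chi(H)$ or $\eta^{-1/2}v(X)$. Those terms, and the terms with a factor $L^{-1}$ coming from \eqref{eq:Xcirc}, are $O_\prec(\Lambda^C\Psi^{1/2})$ in operator norm. Apart from them, the bracket in \eqref{eq:gen2} acts on a word in two ways. It replaces one $u_\zeta$ by $f_t(\zeta)u_\zeta\om u_\zeta$. Or it replaces a subword $u_ih_{i+1}\cdots h_ju_j$ with $i<j$ by
\begin{equation}\label{eq:cut}
\tau(u_j\om u_i\,h_{i+1}\cdots h_j)\;u_i\om u_j.
\end{equation}
The trace in \eqref{eq:cut} is $\prec\Lambda^C\Psi^{1/2}$ by Lemma \ref{lem:gain}(a).

\emph{Step 3: the function $f$.} We have $f_t=\tau(\om u_\zeta)+1/\zeta$. Its noise coefficient is $-\tau(u_\zeta\om u_\zeta(\tilde H-\chi(H)\om))$. The first term of \eqref{eq:gen2} contributes the drift $\tau(u_\zeta\om u_\zeta\cS[u_\zeta])$. Both are $\prec\Lambda^C\Psi^{1/2}$ by Lemma \ref{lem:basic}. By \eqref{eq:L0}, the remaining drift of $f_t\,\partial w_t$ is $\eta f_t\partial f_t$. This is $\prec\Lambda\Psi^{1/2}$ by Lemma \ref{lem:arcs}(b). Therefore
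\[
\sup_{t\le\mathsf T}\ \sup_\cZ|f_t|\prec\Lambda^C\Psi^{1/2}.
\]

\emph{Step 4: words.} Fix $k_0$ with $N^{2-ck_0}\le\Psi$, where $c$ is the constant of Lemma \ref{lem:gain}(b). For words with at most $2r$ open letters and at most $k_0$ chords we prove
\begin{equation}\label{eq:words}
y_t(W)\prec\Lambda^C\Psi^{1/4},
\end{equation}
by downward induction on the number of distinct letters. If $W$ has $2r$ open letters, freeze its chords and use Lemma \ref{lem:long}(a) and \eqref{eq:flat}. If $W$ has $k_0$ chords, use Lemma \ref{lem:gain}(b): each entry of $\cS[W]$ is $L$ times a trace \eqref{eq:trace} in which $Y$ is a matrix unit.

For any other word, apply It\^o's formula to each flattening of $\cS[W]$. The initial value is $\prec\Psi$, by (R4) applied to an innermost chord of $\cS[W]$. The first term of \eqref{eq:gen2} produces words with one more chord, for which \eqref{eq:words} is known. By Steps 2 and 3, the rest of the drift is $\prec\Lambda^C\Psi^{1/2}$. The two quadratic variations in \eqref{eq:mart} are bounded by the time integral of
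\[
\fl{\cS[\tilde\nabla_{\tilde H-\chi(H)\om}W]}^2.
\]
Apart from the term with $\chi(H)$, this involves words with one more open letter, for which \eqref{eq:words} is also known. So \eqref{eq:mart} proves \eqref{eq:words} for $W$, with the supremum over $t\le\mathsf T$.

For small $\kappa$, all three quantities in the stopping rule therefore stay below half their thresholds. They are continuous in $t$, so with overwhelming probability the process is not stopped.

\emph{Step 5: diagrams.} In a diagram at time $t$, substitute
\[
\ell_t(B)=(\eta/\eta_t)^{1/2}(\ell(B)-\chi(B)),\qquad\tau_t=(\eta/\eta_t)\tau,
\]
and expand. These substitutions cost at most $\Lambda^{3k}$. By \eqref{eq:chi}, each $\rho_t\chi(B)$ is a trace of the form \eqref{eq:trace}. In any other trace with one letter, the arcs multiply to $\eta_t^2G_tZG_t$ with $\norm Z\le C$. This gives a matrix $Y$ with $\norm Y+\norm Y_2\prec\Lambda^4$. In traces with at least two letters, Lemma \ref{lem:arcs} reduces all products of arcs to matrices $\eta_tR_t(\zeta)$. By the same lemma the bubbles are $\prec\Psi^{1/4}$, and traces $\tau_t$ without letters are $\prec1$. Lemma \ref{lem:gain}(b) now gives
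\[
\Gamma_t\prec\Lambda^{11k}N^{-ck}\Psi^{e/4}.
\]
For small $\kappa$, this and \eqref{eq:chi} prove the proposition.
\end{proof}

\section{The initial estimate}\label{sec:init}

\begin{proposition}\label{prop:init}
Let $H$ be expanding or a mixing Pauli ensemble. There are $\nu_*>0$ and $0\le t_*\le1-N^{-1/2}$ such that $H_{t_*}$ is $(N^{-\nu_*},N^{-\nu_*})$-regular and $v_{t_*}(H)\prec N^{-\nu_*}$.
\end{proposition}

If $H$ is expanding, take $t_*=0$. Then $K=0$, $\om=I$, $f=0$, $u(\zeta)=-1/\zeta$ and $v(B)=\av B$. The first inequality in Definition \ref{def:exp} gives $\av H\prec N^{-\e/2}$. Thus (R1) and (R4) hold with $\nu_*=\e/2$. Since $\tau=\av\cdot$, conditions (R2) and (R3) follow from (R1).

In the rest of this section $H$ is a mixing Pauli ensemble.

\subsection{Comparison with a small GOE}

Let $\lambda=N^{-\e'}$. Let $\cQ$ consist of $I$ and the strings that have a multiplier of modulus larger than $\lambda$. Put
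\[
\varrho=\lambda^2+|\cQ|N^{-\e},\qquad N'=\lfloor\varrho^{-1/20}\rfloor.
\]
Then $N'$ is at least a positive power of $N$, and $N'\le\min(N^{\e/20},\lambda^{-1/10})$.

The GUE is the Pauli ensemble of the uniform law. The GOE is $(1+1/N)^{1/2}$ times the Pauli ensemble of the uniform law on real strings; this factor will be negligible. Call these two laws and $\mu$ \emph{admissible}. An admissible law has atoms at most $N^{-\e}$, and satisfies $|s(Q)|\le\lambda$ for $Q\notin\cQ$.

Let $\pi$ be a pairing of $\{1,\dots,2k\}$. Let $M$ be the $k\times k$ matrix over $\F_2$ that records which pairs cross. The weight of $\pi$ in Wick's formula for a normalized trace of GOE matrices of size $N'$ is
\begin{equation}\label{eq:goew}
\mathsf w(\pi)=\sum_{D}(N')^{-\rank(M+D)},
\end{equation}
where $D$ runs over the diagonal matrices over $\F_2$. Indeed, $D$ specifies the twisted ribbons in the genus expansion, and $\rank(M+D)$ is the Euler genus of the resulting surface \cite{Mohar}.

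\begin{lemma}\label{lem:weight}
Assign to the pairs $a$ of $\pi$ independent strings $P_a$ with admissible laws, and functions $\sigma_a$ with $|\sigma_a|\le1$. Let $a(i)$ be the pair that contains $i$. Then
\[
\Big|\E\Big[\av{P_{a(1)}\cdots P_{a(2k)}}\prod_a\sigma_a(P_a)\Big]\Big|\le\mathsf w(\pi).
\]
\end{lemma}

\begin{proof}
If $p_a$ is the label of $P_a$, the trace equals $(-1)^{\sum_{a<b}M_{ab}[p_a,p_b]}$. Choose disjoint sets $I,J$ of maximal common size $r$ such that $M_{IJ}$ is invertible. By maximality, $M_{ab}=M_{aJ}M_{IJ}^{-1}M_{Ib}$ for distinct $a,b\notin I\cup J$. Choose $D$ so that $M+D$ satisfies this identity also for $a=b$. Then $\rank(M+D)\le5r$, and hence $\mathsf w(\pi)\ge\varrho^{r/4}$.

Condition on the labels outside $I\cup J$, and apply the Cauchy--Schwarz inequality first in the labels of $I$ and then in those of $J$. The fourth power of the expectation is bounded by
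\[
\E\prod_{a\in I}s_a(y_a)^2\le\E\prod_{a\in I}\big(\lambda^2+\mathbf 1_{y_a\in\cQ}\big),\qquad y_a=\sum_{b\in J}M_{ab}(p_b+p_b').
\]
Here the $p_b'$ are independent copies, and $s_a$ is the function $s$ of the law of $P_a$. Any $j$ rows of $M_{IJ}$ contain an invertible $j\times j$ minor. So the corresponding $y_a$ all lie in $\cQ$ with probability at most $(|\cQ|N^{-\e})^j$. The last expectation is therefore at most $\varrho^r$.
\end{proof}

Let $U_n$ be the orthonormal polynomials of the semicircle law, so that $\sum_ns^nU_n(x)=(1-sx+s^2)^{-1}$. The polynomial $U_n$ is the matching polynomial of a path with $n$ vertices. Let $\Pi$ be a product of factors $U_n(Y)$, where each $Y$ is taken from a family of independent Pauli ensembles with admissible laws. Since $\E Y^2=I$, inclusion and exclusion shows that $\E\av\Pi$ is the sum over those Wick pairings that do not pair two neighbors inside one factor.

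Let $\Pi'$ be obtained by replacing the ensembles with independent copies of $X'$, which is $(1+1/N')^{-1/2}$ times a GOE of size $N'$. Then $\E X'^2=I$. So $\E\av{\Pi'}$ is a sum over the same pairings, with the positive weights $(1+1/N')^{-k}\mathsf w(\pi)$. If the total degree is at most $N'$, Lemma \ref{lem:weight} gives
\begin{equation}\label{eq:dom}
|\E\av\Pi|\le3\,\E\av{\Pi'},
\end{equation}
and this holds pairing by pairing.

We use two standard facts about $X'$. The first is $\mathbb P(\norm{X'}>2+x)\le2e^{-N'x^2/4}$. The second is eigenvalue rigidity \cite{EYY}, in the form that the distances of the eigenvalues from their classical locations have sum $\prec1$. On $[-2-x,2+x]$ we have $|U_n|\le(n+1)e^{n\sqrt x}$ and $|U_n'|\le(n+1)^3e^{n\sqrt x}$. Hence, for $n,n'\le(N')^{1/8}$,
\begin{equation}\label{eq:cheb}
\norm{U_n(X')}\prec n+1,\qquad\av{U_n(X')U_{n'}(X')}-\delta_{nn'}\prec(n+n'+1)^4/N',
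\end{equation}
and these bounds also hold in every $L^p$. Applying \eqref{eq:dom} to $H^{2p}$ with $p=\lfloor\sqrt{N'}\rfloor$ shows that, with overwhelming probability,
\begin{equation}\label{eq:edge}
\norm H\le2+C(N')^{-1/4}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:init} for Pauli ensembles}

Fix $\nu_*>0$ so small that $\eta:=N^{-\nu_*}\ge(N')^{-1/100}$, and let $t=t_*=1-\eta$. Write $K=\sqrt t\,\hat H$, where $\hat H$ has the law of $H$. By \eqref{eq:edge}, for every $D$ we have with overwhelming probability
\begin{equation}\label{eq:series}
R(\zeta)=-\zeta^{-1}\sum_{n\le\eta^{-2}}(\sqrt t/\zeta)^nU_n(\hat H)+O(N^{-D}).
\end{equation}
The polynomial has polynomially bounded moments by \eqref{eq:dom}, so we may also use \eqref{eq:series} inside expectations. Its coefficients are dominated by those of $F=\sum_{n\le\eta^{-2}}t^{n/2}U_n(X')$. By \eqref{eq:cheb},
\[
\norm F\prec\eta^{-2},\qquad\av{F^2}\prec\eta^{-1},\qquad\av F-1\prec\eta^{-4}/N'.
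\]

\emph{Conditions (R0) and (R2)--(R4).} Let $B,B_1,\dots,B_j$ be independent copies of $H$, of $X$, or of the GUE. Put
\[
W=R(\zeta_0)B_1R(\zeta_1)\cdots B_jR(\zeta_j),\qquad W'=FX_1'F\cdots X_j'F
\]
if $j\ge1$. For $j=0$ put $W=R(\zeta)+1/\zeta$ and $W'=F-1$. Let $Y=\bE_B\,BWB$ and $Y'=\av{W'}+W'^T/N'$. By \eqref{eq:dom}, for every fixed $p$,
\[
\E\norm Y^{2p}\le N\,\E\av{(YY^*)^p}\le CN\,\E\norm{Y'}^{2p}+O(N^{-D}).
\]
For fixed $Z,Z'$ we have $\E\av{|ZX_i'Z'|^2}\le2\av{|Z|^2}\av{|Z'|^2}$. Hence $\av{|W'|^2}\prec\eta^{-j-1}$, and so $\norm{W'}\prec(N')^{1/2}\eta^{-(j+1)/2}$. For $j\ge1$ the trace $\av{W'}$ is Gaussian in $X_1'$, and is $\prec\eta^{-2-j/2}/N'$. In all cases we get
\begin{equation}\label{eq:SW}
\norm{\bE_B\,BWB}\prec\eta^{-4-j/2}(N')^{-1/2}\le\eta^{10-j/2}.
\end{equation}

Taking $j=0$ and $B$ a GUE matrix gives $f\prec\eta^{10}$, and thus (R0). Taking $j=0$ and using \eqref{eq:omplus} gives $\norm{\bE(B^\circ)^2}\prec1$, so $\norm{B^\circ}\prec1$. Since the strings are orthonormal,
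\begin{equation}\label{eq:atoms}
\bE|\av{BZ}|^2\le2N^{-\e}\av{Z^*Z}.
\end{equation}
This gives $v(B)\prec N^{-\e/2}/\eta$, then $\norm{\tilde B-B^\circ}\prec\eta^{10}$, and then (R2). In (R4) we may now replace every $\tilde B$ by $B^\circ$. The resulting expression carries the factor $\eta^{j/2}$. By \eqref{eq:SW}, (R4) holds with the bound $\eta^{10}$ for every $j$. Finally (R3) follows from $|\tau(Z)|\le\norm Z/\eta$.

\emph{Condition (R1).} We may replace $\tilde B$ by $B^\circ$, and then $\om$ by $\om_+$. The map $Y\mapsto\D\,BYB$ is diagonal in the Pauli basis. Its eigenvalues have modulus at most $2$, and at most $2\lambda$ outside $\cQ\setminus\{I\}$. Therefore
\begin{equation}\label{eq:gram}
\norm{\D\,B^\circ\otimes B^{\circ T}}\prec\eta^{-1}(\lambda+\norm{\mathsf G}),\qquad\mathsf G=\big(\av{Q\om_+Q'\om_+}\big)_{Q,Q'\in\cQ\setminus\{I\}}.
\end{equation}
The entries of $\mathsf G$ are Lipschitz functions of the Gaussian coefficients of $\hat H$, with constant $\prec N^{-\e/2}/\eta$. By Gaussian concentration, $\norm{\mathsf G-\E\mathsf G}\prec|\cQ|N^{-\e/2}/\eta\le\eta^2$. The law of $\hat H$ is invariant under conjugation by every string, so $\E\mathsf G$ is diagonal.

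The matrix $Q\hat HQ$ is obtained from $\hat H$ by multiplying the coefficients by signs $\sigma(P)$, with $\sum\mu(P)\sigma(P)=s(Q)$. The only non-crossing pairing that contributes to $\E\av{U_n(\hat H)U_{n'}(Q\hat HQ)}$ is the nested one, for $n=n'$. It has weight $s(Q)^n$, and weight $1$ in the corresponding expansion for $X'$. By Lemma \ref{lem:weight} and \eqref{eq:cheb}, the other pairings contribute $O_\prec((n+n'+1)^4/N')$. As $|s(Q)|\le1-\e$, summing \eqref{eq:series} gives
\[
|\E\av{R(\zeta)QR(\zeta')Q}|\prec\sum_n|s(Q)|^n+\eta^{-6}/N'\prec1.
\]
So $\norm{\mathsf G}\prec\eta^2$, and the left side of \eqref{eq:gram} is $\prec\eta$.

If $\beta=1$, the two norms in (R1) agree. If $\beta=2$, apply the same argument to the map $Y\mapsto\D\,BYB^T$. The matrix $\mathsf G$ becomes $(\av{Q\om_+Q'\om_+^T})_{Q,Q'\in\cQ}$. The matrix $Q\hat HQ$ becomes $Q\hat H^TQ$, and $s(Q)$ becomes $s'(Q)$. This completes the proof. \qed

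\section{Proof of the local law}\label{sec:law}

We first combine the previous sections. It is important that the exponent $\theta$ below does not depend on $\delta$.

\begin{theorem}\label{thm:flow}
Let $H$ be expanding or a mixing Pauli ensemble. There is $\theta\in(0,1)$ such that the following holds for every $\delta\in(0,1/2)$. Put $\nu=\min(\theta,\delta)/3$ and $T=1-N^{-1+\delta}$. For $t_*\le t\le T$, the matrix $K_t$ is $(N^{-\theta},N^{-\nu})$-regular, and $\xi_t\prec N^{-c}$ for some $c>0$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:init} we can apply Proposition \ref{prop:short} with $t=t_0=t_*$. This gives $\Gamma_{t_*}\prec N^{-\theta(k+e)}$ for all diagrams, where $\theta$ depends only on $\nu_*$.

Suppose that on $[t_*,t_0]$ we have $\Gamma_t\prec N^{-\theta k-\nu e}$ for all diagrams, and $v_t(H)\prec N^{-c}$. Since $\bE\,v_t(H)^2=\sum_kv_t(A_k)^2$, we get $\xi_t\prec N^{-c}$ and $\norm{K_t}\prec1$. By Lemma \ref{lem:toreg}, $K_t$ is $(N^{-\theta},N^{-\nu})$-regular on this interval. Let $t_1$ be given by $\eta_{t_1}=\max(N^{-\kappa}\eta_{t_0},\eta_T)$, with $\kappa$ from Proposition \ref{prop:short}. That proposition extends the bound on $v_t(H)$ and the a priori bound on diagrams up to $t_1$. Proposition \ref{prop:improve} then restores $\Gamma_t\prec N^{-\theta k-\nu e}$ on $[t_*,t_1]$. Since $\kappa$ depends only on $\nu$, we reach $T$ in a bounded number of steps.
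\end{proof}

The shift $\xi_t=\xi_t(\phi)$ is random, so we must check that the moving windows cover the bulk. We run \eqref{eq:flow} with the same Brownian motions for all $\phi$ in a grid of mesh $h=N^{-100}$.

\begin{lemma}\label{lem:net}
With overwhelming probability, $|\xi_T(\phi)-\xi_T(\phi')|\le h$ for all neighboring grid points $\phi,\phi'$.
\end{lemma}

\begin{proof}
For fixed $H_t$, the velocity $v$ is one and the same function of $Z=z_t(\phi)+\xi_t(\phi)$ for all $\phi$. By Lemma \ref{lem:basic}(b), its derivative at this point satisfies
\[
\partial_Zv(H)=(2\ii\rho)^{-1}\eta^{-1/2}\tau\big((\eta G)^2\ell(H)\big)\prec N^{-\nu/2}\eta^{-1/2}.
\]
Since $v$ is real, $\partial_{\bar Z}v$ obeys the same bound. Within distance $3h$ of $Z$ the second derivatives are $\prec N^{10}$. Stop when $|\xi_t(\phi)-\xi_t(\phi')|$ reaches $h$. Before that time the two values of $Z$ are within $3h$. So the stopped martingale $\xi(\phi)-\xi(\phi')$ has quadratic variation
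\[
\prec h^2\int_{t_*}^T\big(N^{-\nu}/\eta_t+N^{20}h^2\big)\dd t\prec N^{-\nu}h^2.
\]
By \eqref{eq:mart}, with overwhelming probability it never reaches $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
Apply Theorem \ref{thm:flow} with $\delta/2$ in place of $\delta$, and interpolate $\xi_T(\phi)$ linearly between the grid points. By (R0) and Lemma \ref{lem:net}, with overwhelming probability,
\[
\big|\av{(H_T-w_T(\zeta)-\xi_T(\phi))^{-1}}+1/\zeta\big|\le N^{-c},\qquad|\xi_T(\phi)|\le N^{-c},
\]
for all $\phi$ and all $\zeta=re^{\ii\phi}\in\cZ$. The Stieltjes transform of the semicircle law of variance $T$ is H\"older continuous and equals $-1/\zeta$ at $w_T(\zeta)$. Thus the local law for $H_T$ holds at all the points $w_T(\zeta)+\xi_T(\phi)$.

Given $y\in[1-T,20]$, choose $r=r(\phi)\ge1$ with $(r-T/r)\sin\phi=y$. The real part of the corresponding point is $(r+T/r)\cos\phi+\xi_T(\phi)$. It is continuous in $\phi$, and $r+T/r\ge2\sqrt T$. So it takes every value in $[-2+\kappa,2-\kappa]$ if $\phi_0$ is small. Since $T^{-1/2}H_T$ has the law of $H$, the theorem follows.
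\end{proof}

\section{Proof of bulk universality}\label{sec:univ}

Take $\delta=\theta/100$ in Theorem \ref{thm:flow}. In this section $\eta=1-T$, $L=N^\delta$ and $\Phi=N^{-\theta}$. We condition on the Brownian motions up to time $T$. The matrix $H_1$ has the law of $H$, and its conditional law is that of $H_T+\sqrt\eta\,H$ with an auxiliary copy of $H$. We first replace this last increment by $\sqrt\eta\,X$, and then apply the theorem of Landon and Yau.

\subsection{Replacing the last increment}

\begin{lemma}\label{lem:compare}
There is $c>0$ such that, with overwhelming probability,
\[
\big|\bE\,\mathcal O_i(H_T+\sqrt\eta\,H)-\bE\,\mathcal O_i(H_T+\sqrt\eta\,X)\big|\le N^{-c}.
\]
\end{lemma}

\begin{proof}
Theorem \ref{thm:law} applies to $T^{-1/2}H_T$ down to the scale $N^{-1+\delta/2}$. So with overwhelming probability $\lambda_i(H_T)=\gamma_i+o(1)$ and $\lambda_{i+l}(H_T)-\lambda_i(H_T)\le\eta$. By Lemma \ref{lem:net}, if $\phi_0$ is small there is then a grid point $\phi$ for which $K=K_T$ satisfies
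\begin{equation}\label{eq:near}
|\lambda_j(K)-E|\le2\eta,\qquad i\le j\le i+l.
\end{equation}
By a union bound it suffices to fix $\phi$ and to work on the event \eqref{eq:near}. Let
\[
V_s=\eta\big(\sqrt s\,\ell(H)+\sqrt{1-s}\,\ell(X)\big),\qquad0\le s\le1.
\]
Adding a scalar does not change the gaps, so we must compare $\bE\,\mathcal O_i(K+V_s)$ at $s=1$ and $s=0$. Use Lemma \ref{lem:res} with $\Lambda=L$. The functions $x\pm\frac14|x-E-\ii L\eta|$ are increasing. Hence \eqref{eq:form} and \eqref{eq:near} give $|\lambda_j(K+V_s)-E|\le L\eta/2$ for $i\le j\le i+l$.

Fix a smooth function $\psi$ that decreases from $1$ on $(-\infty,-1]$ to $0$ on $[0,\infty)$. Put $\eta_1=\eta/L^2=1/(NL)$, and define the following functions of a Hermitian matrix $Y$:
\[
n_x=\tr\psi\Big(\frac{Y-x}{\eta_1}\Big),\qquad\hat\lambda_j=E-L\eta+\int_{E-L\eta}^{E+L\eta}\psi(n_x-j)\,\dd x.
\]
The integrand is $1$ for $x\le\lambda_j$ and $0$ for $x\ge\lambda_j+\eta_1$. So $N|\hat\lambda_j-\lambda_j|\le1/L$ whenever $|\lambda_j-E|\le L\eta/2$. At a cost $O(1/L)$ we may therefore replace $\mathcal O_i$ by the smooth function $\hat{\mathcal O}$ built from the $\hat\lambda_j$. Gaussian integration by parts gives
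\[
\frac{\dd}{\dd s}\bE\,\hat{\mathcal O}(K+V_s)=\tfrac12\bE\,\D\nabla^2\hat{\mathcal O}(K+V_s),
\]
where $\nabla$ is the derivative in the direction $\eta\ell(B)$. Since $NL\eta=L^2$, the chain rule expresses $\D\nabla^2\hat{\mathcal O}$ as an integral, of total mass $O(L^4)$, of the quantities $\D\nabla^2n_x$ and $\D(\nabla n_x\nabla n_{x'})$.

By the Helffer--Sj\"ostrand formula there is a complex measure $\varpi$ on $\{|w-x|\le2\eta_1\}$ with
\[
\frac1{\eta_1}\psi'\Big(\frac{y-x}{\eta_1}\Big)=\int\frac{\varpi(\dd w)}{y-w},\qquad\int\varpi(\dd w)=0,\qquad\int\frac{\eta_1^2}{|\im w|^2}\,|\varpi|(\dd w)\le C.
\]
Let $u_w$ be the matrix in Lemma \ref{lem:res}. That lemma gives $\norm{u_w-u(e^{\ii\phi})}_2\prec L^4\eta_1/|\im w|$ on the support of $\varpi$. Moreover,
\[
\nabla n_x=L\int\tau\big((u_w-u(e^{\ii\phi}))\tilde B\big)\,\varpi(\dd w),\qquad\D\nabla^2n_x=-L\int\tau(u_w\cS[u_w])\,\varpi(\dd w).
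\]
By (R2), $\D(\nabla n_x\nabla n_{x'})\prec L^{10}\Phi$. By Lemma \ref{lem:basic}(d), $\D\nabla^2n_x\prec L^9\Phi^{1/2}$. The derivative in $s$ is thus $\prec L^{14}\Phi^{1/2}\le N^{-\theta/3}$.
\end{proof}

\subsection{Comparison with the GOE and GUE}

The following statement combines Theorem 2.5 and Lemma 3.2 of \cite{LY}. It is written there for $\beta=1$, and, as noted there, holds for $\beta=2$ with notational changes.

\begin{theorem}[Landon--Yau]\label{thm:LY}
Let $V$ be deterministic with $\norm V\le N^C$. Let $\eta_-\ge1/N$, $\eta_+\le N^{-c}$ and $N^c\eta_-\le\eta\le N^{-c}\eta_+$. Suppose that
\[
c\le\im\av{(V-x-\ii y)^{-1}}\le C\qquad\text{for }|x-E_0|<\eta_+,\quad\eta_-\le y\le10.
\]
Let $\rho_{fc}$ be the density of the free convolution of the spectral measure of $V$ with the semicircle law of variance $\eta$. Suppose that its $i/N$ quantile $\gamma_i'$ satisfies $|\gamma_i'-E_0|<\eta_+/2$, where $i$ is a bulk label. Then $\rho_{fc}(\gamma_i')\asymp1$, and for some $c'>0$,
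\[
\E\,O\Big(\big(N\rho_{fc}(\gamma_i')(\lambda_{i+j}-\lambda_i)(V+\sqrt\eta\,X)\big)_{1\le j\le l}\Big)=\E\,\mathcal O_i(X)+O(N^{-c'}).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Let $V=H_T$, and work on the event where Theorem \ref{thm:law} and Lemma \ref{lem:compare} hold and $\norm V\le N$. The spectral measure of $V$ converges to the semicircle law, and so does $\rho_{fc}$. Hence $\gamma_i'=\gamma_i+o(1)$. By the local law, Theorem \ref{thm:LY} applies with $E_0=\gamma_i'$, $\eta_-=N^{-1+\delta/2}$ and $\eta_+=N^{-1/4}$.

Let $m_{fc}$ be the boundary value of the Stieltjes transform of $\rho_{fc}$ at $\gamma_i'$. It satisfies
\[
m_{fc}=\av{(V-\gamma_i'-\eta m_{fc})^{-1}},\qquad\im m_{fc}\asymp1,\qquad|m_{fc}|\le\eta^{-1/2}.
\]
The local law therefore gives $\rho_{fc}(\gamma_i')=\rho_{sc}(\gamma_i)+o(1)$. Since $O$ is smooth and compactly supported, it follows that
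\[
\bE\,\mathcal O_i(H_T+\sqrt\eta\,X)=\E\,\mathcal O_i(X)+o(1),
\]
uniformly in the bulk labels. Combining this with Lemma \ref{lem:compare} and averaging over the Brownian motions proves the theorem.
\end{proof}

\end{document}
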